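\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{que}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\newcommand\sO{{\mathcal O}}
\newcommand\Z{{\mathbb Z}}
\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbb P}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}

\title[Very ample bundles on \'etale covers]{\'Etale covers, theta functions and very ample bundles on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every line bundle of positive degree on a complex projective curve of genus $g\ge 2$ becomes very ample on a finite \'etale cover. One cover, of explicitly bounded degree, works for all these line bundles at once. More generally, a vector bundle of rank $r$ becomes very ample on an \'etale cover if all its quotients have slope greater than $(1-1/r)(g-1)$. The proofs use theta functions on Jacobians, both to separate points and to annihilate extension classes. We also give an ample line bundle on a surface in an abelian variety which acquires no section on any \'etale cover.
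\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setup}
This note concerns the following problem: when does an ample bundle become very ample after a finite \'etale base change? We solve it for line bundles on curves, and we obtain a criterion and a numerical bound in higher rank.

We work over $\C$. Curves are smooth, projective and connected, and a \emph{cover} is always finite, \'etale and connected. A vector bundle has a property \emph{virtually} if its pullback to some cover has that property. For a nonzero vector bundle $F$ on a curve, $\mu_{\min}(F)$ denotes the smallest slope of a nonzero quotient bundle of $F$.

\begin{defn}
A vector bundle $F$ on a curve is \emph{$k$-very ample} if $F(-D)$ is globally generated for every effective divisor $D$ with $0\le\deg D\le k$. It is \emph{positively filtered} if it has a filtration by subbundles whose successive quotients are line bundles of positive degree.
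\end{defn}

Equivalently, $F$ is $k$-very ample if $H^0(F)\to H^0(F|_D)$ is surjective for all effective $D$ of degree $k+1$. We write \emph{very ample} for $1$-very ample. For line bundles this is the usual notion, and in general it implies that $\sO_{\P(F)}(1)$ is very ample.

Let $X$ be a curve of genus $g\ge2$, and let $L$ be a line bundle of degree $d>0$. On a cover of degree $N$, the genus is $N(g-1)+1$ and the pullback of $L$ has degree $Nd$. If $d>2g-2$, this pullback is therefore very ample for all large $N$. If $d<g-1$, on the other hand, its Euler characteristic tends to $-\infty$. In that range a very general $L$ has no sections on any abelian cover (Lemma \ref{lem:abelian}).

\subsection{Statement of results}
Our main theorem says that no lower bound on $d$ is needed, and that the cover can be chosen independently of $L$.

\begin{theorem}\label{thm:line}
Let $X$ be a curve of genus $g\ge2$.
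\begin{enumerate}
\item There is a cover $\pi\colon Y\to X$ of degree at most $g^{2g+1}$ such that $\pi^*L$ is very ample for every line bundle $L$ on $X$ of degree at least $2$.
\item There is a cover $\pi'\colon Y'\to X$ of degree at most $2(2g-1)^{4g-1}$ such that $\pi'^*L$ is very ample for every ample line bundle $L$ on $X$.
\end{enumerate}
\end{theorem}

In higher rank, virtual very ampleness is governed by line subbundles.

\begin{theorem}\label{thm:criterion}
For a nonzero vector bundle $F$ on a curve of genus at least $2$, the following are equivalent.
\begin{enumerate}
\item $F$ is ample and virtually globally generated.
\item $F$ is virtually positively filtered.
\item For every $k\ge1$, $F$ is virtually $k$-very ample.
\item $F$ is virtually very ample.
\end{enumerate}
\end{theorem}

This criterion yields a numerical condition, which in rank one reduces to ampleness.

\begin{theorem}\label{thm:slope}
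Let $F$ be a vector bundle of rank $r$ on a curve of genus $g\ge2$. If
\[
\mu_{\min}(F)>\Big(1-\frac1r\Big)(g-1),
\]
then $F$ is virtually $k$-very ample for every $k\ge1$.
\end{theorem}

We record three consequences. The last two apply to many bundles whose slope is below the bound of Theorem \ref{thm:slope}.

\begin{cor}\label{cor:main}
Let $X$ be a curve of genus at least $2$.
\begin{enumerate}
\item[(a)] There is a cover of $X$ all of whose fibers are very ample divisors.
\item[(b)] An extension of two virtually very ample bundles on $X$ is virtually very ample.
\item[(c)] If $E$ is a flat bundle on $X$ with virtually solvable monodromy and $L$ is an ample line bundle, then $E\otimes L$ is virtually very ample.
\end{enumerate}
\end{cor}

In higher dimension, part of the construction survives for classes that come from the Albanese variety.

\begin{prop}\label{prop:higher}
Let $X$ be a smooth projective variety whose Albanese map $a\colon X\to A$ is unramified. Let $L$ be a line bundle such that $L^m$ is numerically equivalent to $a^*H$, for some $m>0$ and some ample line bundle $H$ on $A$. Then for every $k\ge1$ there is a cover of $X$ on which the pullback of $L$ generates $k$-jets at every point.
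\end{prop}

Theorem \ref{thm:line} itself, however, is special to curves.

\begin{prop}\label{prop:example}
There is a smooth surface $S$ in an abelian variety, and an ample line bundle on $S$, whose pullback to every cover of $S$ has no nonzero section.
\end{prop}

\subsection{Sketch of the construction}
The theta bundle on the Jacobian $J$ has degree $g$ on $X$. A line bundle $L$ of degree $d$ is thus numerically $d/g$ times the theta bundle. Let $Z\subset J$ be the preimage of $X$ under multiplication by $g$. On $Z$, the pullback of $L$ differs from an ample line bundle on $J$ by a torsion line bundle. We observe that this torsion bundle is $\tau^d$, for a single $\tau$ independent of $L$. The curve $Y$ is the cyclic cover of $Z$ which trivializes $\tau$.

Theta functions now give sections of $L$ on $Y$. They all lie in one eigenspace of the deck group of $Y\to Z$, so they cannot separate the fibers of this map. To separate those fibers we use the theta functions attached to $L(-x)$, for a variable point $x\in X$. These lie in the adjacent eigenspace.

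The same sections annihilate $H^1(X,\sO_X)$, because the products can be computed on $J$, where ample line bundles have no higher cohomology. This allows us to lift sections through extensions, and Theorem \ref{thm:criterion} follows by iterating the construction.

\subsection{Comparison with earlier work}
Biswas and Parameswaran \cite{BP} proved that an ample vector bundle on a curve becomes globally generated after pullback by a finite morphism, which is allowed to ramify. For \'etale covers, Yeung \cite{Y} and G.~and L.~F.~Di Cerbo \cite{DD} showed that the Seshadri constants of an ample line bundle $L$ can be made arbitrarily large, under suitable hypotheses; in \cite{DD} it suffices that the algebraic fundamental group be large. It follows that the adjoint bundle $K_X\otimes L$ is virtually very ample. On a curve, adjoint bundles are those of degree greater than $2g-2$. Theorem \ref{thm:line} replaces $2g-2$ by the optimal value $0$, and Proposition \ref{prop:example} shows that the factor $K_X$ cannot be omitted in the generality of \cite{DD}.

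Two ideas in our proofs have earlier sources. Raynaud \cite{R} used multiples of the theta bundle to construct semistable bundles of slope $g/n$ all of whose twists by line bundles of degree zero have sections. The existence of sections in Proposition \ref{prop:theta}(1) is essentially the case $n=g$ of his construction, read on a cover. The use of multiplication on the Albanese variety to annihilate $H^1(\sO_X)$ by sections of small degree is due to Roberts, Singh and Srinivas \cite{RSS}, in the setting of finite extensions of graded rings. What we add is the separation of points on a single \'etale cover, and the passage to higher rank.

Corollary \ref{cor:main}(a) is related to Prill's problem, which asks whether all fibers of a cover can move in a pencil. Landesman and Litt \cite{LL} found such covers in genus $2$ and asked about higher genus. Corollary \ref{cor:main}(a) gives the stronger property that each fiber is a hyperplane section in some projective embedding.

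Our results do not settle the problem for all ample vector bundles. The range $0<\mu_{\min}(F)\le(1-1/r)(g-1)$ remains open for $r\ge2$.

\begin{que}
Is the bound in Theorem \ref{thm:slope} optimal for $r\ge2$?
\end{que}

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:theta} we construct the cover $Y$, and in Section \ref{sec:ext} we apply it to extensions. The three theorems and Corollary \ref{cor:main} are proved in Section \ref{sec:proofs}. Sections \ref{sec:higher} and \ref{sec:example} contain the proofs of Propositions \ref{prop:higher} and \ref{prop:example}.

\section{Jacobians and maximal subbundles}\label{sec:prelim}

Let $X$ be a curve of genus $g\ge2$, let $a\colon X\hookrightarrow J$ be an Abel--Jacobi embedding, and let $\Theta$ be a symmetric line bundle defining the principal polarization of $J$. We write $[n]$ for multiplication by $n$. We use the following standard facts; see \cite[Chapters 2--4 and 11]{BL}.
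\begin{enumerate}
\item[(J1)] We have $\deg a^*\Theta=g$, and $\pi_1(X)\to\pi_1(J)$ is surjective. The restriction maps $\Pic^0(J)\to\Pic^0(X)$ and $H^1(J,\sO_J)\to H^1(X,\sO_X)$ are isomorphisms.
\item[(J2)] We have $[n]^*\Theta\cong\Theta^{n^2}$, and $[n]^*P\cong P^n$ for $P\in\Pic^0(J)$.
\item[(J3)] On any abelian variety, let $H$ be ample and let $P\in\Pic^0$. Then $H^m\otimes P$ has no higher cohomology for $m\ge1$, is globally generated for $m\ge2$, and is very ample for $m\ge3$.
\end{enumerate}

Quotients of ample vector bundles are ample. A vector bundle is ample if and only if its pullback by a finite surjective morphism is ample. Pullback by a cover $\pi$ of curves preserves semistability, and hence Harder--Narasimhan filtrations, so that
\begin{equation}\label{eq:mu}
\mu_{\min}(\pi^*F)=\deg(\pi)\,\mu_{\min}(F).
\end{equation}
For these statements, see \cite[Sections 6.1 and 6.4]{Laz}. Finally, we need the following bound from \cite{MS}.

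\begin{theorem}[Mukai--Sakai]\label{thm:MS}
A vector bundle $F$ of rank $r$ on a curve of genus $h$ has a line subbundle of degree at least $\big(\deg F-(r-1)h\big)/r$.
\end{theorem}

\section{The theta cover}\label{sec:theta}

We keep the notation of Section \ref{sec:prelim}. Let $Z=[g]^{-1}(a(X))\subset J$, and let $q\colon Z\to X$ be the map induced by $[g]$. It is \'etale of degree $g^{2g}$, and $Z$ is connected by (J1).

Let $M$ be a line bundle of degree $d$ on $X$. By (J1), there is a unique $P_M\in\Pic^0(J)$ with
\[
M^g\cong a^*(\Theta^d\otimes P_M).
\]
Define
\[
H_M=\Theta^{gd}\otimes P_M\in\Pic(J).
\]
By uniqueness of $P_M$, the map $M\mapsto H_M$ is a group homomorphism.

\begin{lemma}\label{lem:tau}
There is a line bundle $\tau$ on $Z$, with $\tau^g\cong\sO_Z$, such that
\begin{equation}\label{eq:tau}
q^*M\cong H_M|_Z\otimes\tau^{\deg M}\qquad\text{for all }M\in\Pic(X).
\end{equation}
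\end{lemma}

\begin{proof}
By (J2),
\[
q^*M^g\cong\big([g]^*(\Theta^d\otimes P_M)\big)|_Z\cong\big(\Theta^{g^2d}\otimes P_M^g\big)|_Z=H_M^g|_Z.
\]
Therefore $M\mapsto q^*M\otimes H_M^{-1}|_Z$ is a homomorphism from $\Pic(X)$ to the $g$-torsion subgroup of $\Pic(Z)$. It vanishes on the divisible group $\Pic^0(X)$, so it factors through $\deg\colon\Pic(X)\to\Z$. We take $\tau$ to be the image of $1$.
\end{proof}

Let $e$ be the order of $\tau$, which divides $g$. Fix an isomorphism $\tau^e\cong\sO_Z$, and let $Y$ be the curve $\{v : v^{\otimes e}=1\}$ in the total space of $\tau$. The projection $\rho\colon Y\to Z$ is \'etale and cyclic of degree $e$. It is connected because $e$ is the exact order of $\tau$. The tautological section
\[
t\in H^0(Y,\rho^*\tau)
\]
vanishes nowhere. At the $e$ points over a point $z\in Z$, it takes $e$ distinct values in the line $\tau_z$.

\begin{defn}
We call $\pi=q\circ\rho\colon Y\to X$ the \emph{theta cover} of $X$. Its degree is at most $g^{2g+1}$.
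\end{defn}

Let $\varphi\colon Y\to J$ be the composition of $\rho$ with the inclusion of $Z$, so that $a\circ\pi=[g]\circ\varphi$. For each $M$, fix an isomorphism \eqref{eq:tau} on $Z$. Multiplication by $t^d$, where $d=\deg M$, is then an isomorphism $\varphi^*H_M\to\pi^*M$. Put
\[
V_M=\{\,t^d\cdot\varphi^*\sigma : \sigma\in H^0(J,H_M)\,\}\subset H^0(Y,\pi^*M).
\]

\begin{prop}\label{prop:theta}
Let $M$ be a line bundle of degree $d\ge1$ on $X$.
\begin{enumerate}
\item The space $V_M$ generates $\pi^*M$.
\item For all $v\in V_M$ and $\xi\in H^1(X,\sO_X)$, we have $v\cdot\pi^*\xi=0$ in $H^1(Y,\pi^*M)$.
\item If $d\ge2$, then $\pi^*M$ is very ample.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $gd\ge2$, the line bundle $H_M$ is globally generated by (J3).

(2) By (J1), we can write $\xi=a^*\eta$ with $\eta\in H^1(J,\sO_J)$. Then $\pi^*\xi=\varphi^*[g]^*\eta$. For $v=t^d\varphi^*\sigma$ we obtain
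\[
v\cdot\pi^*\xi=t^d\cdot\varphi^*\big(\sigma\cdot[g]^*\eta\big).
\]
The class $\sigma\cdot[g]^*\eta$ lies in $H^1(J,H_M)$, which is zero by (J3).

(3) Now $gd\ge4$, so $H_M$ is very ample. The morphism defined by $V_M$ is thus the \'etale map $\rho$ followed by a projective embedding of $Z$. It separates tangent vectors, and it separates points with different images in $Z$. It remains to separate two distinct points $y,y'$ lying over the same point $z\in Z$.

Choose $x\in X$ with $x\ne q(z)$, let $s_x$ be the canonical section of $\sO_X(x)$, and put $N=M(-x)$. Since $\deg N=d-1\ge1$, both $H_M$ and $H_N$ are globally generated. Choose $\sigma\in H^0(J,H_M)$ and $\sigma'\in H^0(J,H_N)$ which do not vanish at $z$. By \eqref{eq:tau}, they give sections
\[
\alpha=\sigma|_Z\in H^0(Z,q^*M\otimes\tau^{-d}),\qquad
\beta=q^*s_x\cdot\sigma'|_Z\in H^0(Z,q^*M\otimes\tau^{1-d}),
\]
neither of which vanishes at $z$. The sections $t^d\rho^*\alpha$ and $t^{d-1}\rho^*\beta$ of $\pi^*M$ are therefore nonzero at $y$ and at $y'$. Their ratio is the rational function
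\[
t\cdot\rho^*(\alpha/\beta).
\]
Here $\alpha/\beta$ is a rational section of $\tau^{-1}$ on $Z$ which is regular and nonzero at $z$. Since $t(y)\ne t(y')$ in $\tau_z$, the ratio takes different values at $y$ and $y'$.
\end{proof}

\section{Extensions of globally generated bundles}\label{sec:ext}

An extension of vector bundles that does not split on $X$ does not split on any cover, because of the trace map. Nevertheless, Proposition \ref{prop:theta}(2) shows that, after a twist of degree one, the extension class no longer obstructs global generation on the theta cover.

\begin{lemma}\label{lem:ext}
Let $0\to F'\to F\to F''\to0$ be an exact sequence of vector bundles on $X$, with $F'$ and $F''$ globally generated. Let $M$ be a line bundle of positive degree, and let $\pi\colon Y\to X$ be the theta cover. Then $\pi^*(F\otimes M)$ is globally generated.
\end{lemma}

\begin{proof}
The evaluation map $H^0(X,F')\otimes\sO_X\to F'$ is surjective. As $X$ is a curve, so is the multiplication map
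\[
H^0(X,F')\otimes H^1(X,\sO_X)\to H^1(X,F').
\]
Proposition \ref{prop:theta}(2) therefore gives
\begin{equation}\label{eq:kill}
V_M\cdot\pi^*H^1(X,F')=0\quad\text{in }H^1\big(Y,\pi^*(F'\otimes M)\big).
\end{equation}
Let $s\in H^0(X,F'')$, with coboundary $\delta(s)\in H^1(X,F')$, and let $v\in V_M$. The coboundary of the section $v\cdot\pi^*s$ of $\pi^*(F''\otimes M)$ is $v\cdot\pi^*\delta(s)$, which vanishes by \eqref{eq:kill}. Hence $v\cdot\pi^*s$ lifts to $\pi^*(F\otimes M)$.

By Proposition \ref{prop:theta}(1), the sections $v\cdot\pi^*s$ generate $\pi^*(F''\otimes M)$, and the subbundle $\pi^*(F'\otimes M)$ is globally generated. The lifts, together with the sections of this subbundle, generate $\pi^*(F\otimes M)$.
\end{proof}

From now on we use freely that a curve of genus at least $2$ has covers of every degree, and that any two covers are dominated by a third. Global generation and positive filtrations are preserved by pullback to a cover.

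\begin{prop}\label{prop:gg}
A positively filtered bundle on a curve of genus at least $2$ is virtually globally generated.
\end{prop}

\begin{proof}
We argue by induction on the rank, for all curves at once. In rank one, this is Proposition \ref{prop:theta}(1).

Let $F$ be positively filtered of rank $r\ge2$. After passing to a double cover, we may assume that all the successive quotients have degree at least $2$. Choose a line bundle $M$ of degree $1$. Then $G=F\otimes M^{-1}$ is positively filtered, so there is an exact sequence
\[
0\to G'\to G\to G''\to0
\]
with $G'$ and $G''$ positively filtered of smaller rank. By induction, there is a cover $X_1$ on which both become globally generated. The pullback of $M$ to $X_1$ has positive degree. By Lemma \ref{lem:ext}, the bundle $F=G\otimes M$ becomes globally generated on the theta cover of $X_1$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

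\begin{proof}[Proof of Theorem \ref{thm:line}]
For (1), take the theta cover and apply Proposition \ref{prop:theta}(3).

For (2), let $X'\to X$ be a double cover. The curve $X'$ has genus $2g-1$, and every ample line bundle on $X$ pulls back to a line bundle of degree at least $2$ on $X'$. By (1), the theta cover $Y'$ of $X'$ has the required property. Its degree over $X'$ is at most $(2g-1)^{4g-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
$(1)\Rightarrow(2)$. It suffices to show that an ample and globally generated bundle $F$ of rank $r\ge1$ is positively filtered. We have $h^0(F)>r$, since otherwise $F$ would be trivial. So some nonzero section of $F$ vanishes at a given point. The saturation of the subsheaf that it generates is a line subbundle of positive degree. If $r>1$, the quotient is again ample and globally generated, and we conclude by induction on $r$.

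$(2)\Rightarrow(3)$. After passing to a cover, we may assume that $F$ is filtered with line bundle quotients of degree at least $2k+1$. Choose a line bundle $L$ of degree $2$, and write $F=G\otimes L^k$. Then $G$ is positively filtered. By Proposition \ref{prop:gg}, it becomes globally generated on a cover $X_1$.

Let $Y$ be the theta cover of $X_1$, and denote pullbacks to $Y$ by a subscript. The bundle $G_Y$ is globally generated, and $L_Y$ is very ample by Proposition \ref{prop:theta}(3). For an effective divisor $D=y_1+\dots+y_j$ on $Y$ with $j\le k$, we have
\[
F_Y(-D)\cong G_Y\otimes L_Y(-y_1)\otimes\dots\otimes L_Y(-y_j)\otimes L_Y^{k-j}.
\]
Every factor is globally generated. Thus $F_Y$ is $k$-very ample.

$(3)\Rightarrow(4)$ is immediate.

$(4)\Rightarrow(1)$. Suppose that the pullback $F_Y$ to a cover $Y$ is very ample. Then $F_Y$ is globally generated. For a point $y\in Y$, it is also a quotient of a direct sum of copies of $\sO_Y(y)$. Hence $F_Y$ is ample, and so is $F$.
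\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slope}]
By Theorem \ref{thm:criterion}, it suffices to show that $F$ is virtually positively filtered. We use induction on $r$, for all curves at once. The case $r=1$ is the hypothesis.

Let $r\ge2$, and let $p\colon X_1\to X$ be a cover of degree $N$, so that $X_1$ has genus $h=N(g-1)+1$. By Theorem \ref{thm:MS}, the bundle $p^*F$ has a line subbundle $L$ with
\[
\deg L\ge N\Big(\frac{\deg F}{r}-\Big(1-\frac1r\Big)(g-1)\Big)-\Big(1-\frac1r\Big).
\]
Since $\deg F/r\ge\mu_{\min}(F)$, this is positive for large $N$. Every quotient of $Q=p^*F/L$ is a quotient of $p^*F$, so \eqref{eq:mu} gives
\[
\mu_{\min}(Q)\ge N\mu_{\min}(F)>\Big(1-\frac1r\Big)(h-1)\ge\Big(1-\frac1{r-1}\Big)(h-1).
\]
By induction, $Q$ becomes positively filtered on a cover of $X_1$. The pullback of $F$ to that cover is then positively filtered as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
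For (a), apply Theorem \ref{thm:line}(2) to the line bundles $\sO_X(x)$, $x\in X$. Part (b) holds because condition (2) of Theorem \ref{thm:criterion} is stable under extensions.

For (c), the Lie--Kolchin theorem shows that a finite index subgroup of $\pi_1(X)$ acts by triangular matrices in a suitable basis. On the corresponding cover, $E$ is filtered by flat line bundles, which have degree zero. So $E\otimes L$ is virtually positively filtered, and Theorem \ref{thm:criterion} applies.
\end{proof}

\section{Behavior in higher dimension}\label{sec:higher}

On a curve, every ample class is proportional to the restriction of the theta class. In higher dimension, the analogous property has to be assumed.

\begin{proof}[Proof of Proposition \ref{prop:higher}]
A numerically trivial line bundle on $X$ has a positive power in $\Pic^0(X)=a^*\Pic^0(A)$. After replacing $m$ by a multiple, and $H$ by the corresponding power twisted by an element of $\Pic^0(A)$, we may assume that $L^m\cong a^*H$.

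Let $n$ be a multiple of $m$ with $n^2/m\ge3k$. Let $Z$ be a connected component of the fiber product of $a$ and $[n]\colon A\to A$, with projections $q\colon Z\to X$ and $b\colon Z\to A$. Then $q$ is a cover, $b$ is unramified, and $a\circ q=[n]\circ b$.

The line bundle $[n]^*H\otimes H^{-n^2}$ lies in the divisible group $\Pic^0(A)$, so it equals $P^m$ for some $P\in\Pic^0(A)$. Put $H'=H^{n^2/m}\otimes P$. Then
\[
q^*L^m\cong b^*[n]^*H\cong(b^*H')^m.
\]
Thus $q^*L\otimes(b^*H')^{-1}$ is torsion, and it becomes trivial on a cover $Y\to Z$. On $Y$, the pullback of $L$ is the pullback of $H'$ by the unramified map $Y\to A$.

By (J3), $H'$ is a tensor product of $k$ very ample line bundles, so it generates $k$-jets everywhere. An unramified map induces surjections on completed local rings. The pullback of $H'$ therefore also generates $k$-jets everywhere.
\end{proof}

\section{An ample line bundle which is not virtually effective}\label{sec:example}

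We first check that the nonabelian covers in Theorem \ref{thm:line} cannot be avoided.

\begin{lemma}\label{lem:abelian}
Let $C$ be a curve of genus $g\ge2$, let $1\le d\le g-1$, and let $M\in\Pic^d(C)$ be very general. Then $H^0(C,M\otimes P)=0$ for every torsion line bundle $P$. In particular, $M$ has no nonzero section on any abelian cover of $C$.
\end{lemma}

\begin{proof}
The effective classes form a closed subset of $\Pic^d(C)$ of dimension at most $d<g$. It suffices to take $M$ outside the countably many translates of this subset by torsion points. For an abelian cover $\pi$, the direct image of the structure sheaf is a sum of torsion line bundles. The last assertion follows from the projection formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $C$ be a nonhyperelliptic curve of genus $g\ge3$, and let $S=\Sym^2C$, with quotient map $u\colon C\times C\to S$. The Abel--Jacobi map embeds the smooth surface $S$ in the Jacobian of $C$, and $\pi_1(S)\cong H_1(C,\Z)$ is abelian.

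Choose $M$ as in Lemma \ref{lem:abelian}. The natural involution of $M\boxtimes M$ acts trivially on the fibers over the diagonal, so $M\boxtimes M\cong u^*L$ for a line bundle $L$ on $S$. Since $u$ is finite and surjective, $L$ is ample.

Let $\pi\colon S'\to S$ be any cover. It is abelian, so $\pi_*\sO_{S'}$ is a direct sum of flat line bundles $T$ of finite order. For each of them, $u^*T\cong P\boxtimes P'$ with $P$ and $P'$ torsion line bundles on $C$. Hence
\[
H^0(S,L\otimes T)\subset H^0(C,M\otimes P)\otimes H^0(C,M\otimes P')=0.
\]
Summing over $T$, we get $H^0(S',\pi^*L)=0$.
\end{proof}

\begin{remark}
As a subvariety of an abelian variety, $S$ has large algebraic fundamental group. By \cite[Theorem 1.3]{DD}, the Seshadri constants of the pullbacks of $L$ are unbounded, although none of these pullbacks has a section.
\end{remark}

\end{document}
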